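\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\tf}{\tilde f}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fe}{\mathfrak e}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title[Fluid limit of the Broadwell model to BV solutions]{Fluid dynamic limit of the Broadwell model to entropy solutions of small total variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Justifying the fluid limit of a kinetic equation once shocks have formed and begun to interact is a classical problem. We solve it for the Broadwell model of the Boltzmann equation when the initial density and momentum have small total variation: as the mean free path vanishes, the kinetic solutions converge, for all positive times, to the Maxwellian of the entropy solution. The limit is moreover H\"older stable under arbitrarily large perturbations of finite entropy. The proof uses a weighted relative entropy with shifts and has two new ingredients: 1) shocks are shifted in time instead of space, which turns the entropy production into a Dirichlet integral; 2) the shock profile is switched off by a cut-off wherever the solution is far from it, at a cost paid by the entropy production.
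\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}

Consider the one-dimensional Broadwell model \cite{Br} of the Boltzmann equation
\begin{equation}\label{B}
\begin{cases}
\partial_tf_+^\e+\partial_xf_+^\e=\frac1\e Q(f^\e),\\[1mm]
\partial_tf_0^\e=-\frac1{2\e}Q(f^\e),\\[1mm]
\partial_tf_-^\e-\partial_xf_-^\e=\frac1\e Q(f^\e),
\end{cases}
\qquad Q(f)=f_0^2-f_+f_-,
\end{equation}
for $t>0$, $x\in\R$. Here $f=(f_-,f_0,f_+)\ge0$ collects the densities of particles with velocity $j=-1,0,1$, and $\e>0$ is the mean free path. Bounded nonnegative data give a unique global solution, bounded on $[0,T]\times\R$ in terms of $T/\e$ and the bound of the data \cite{Ta}. The density and the momentum are $\rho=f_-+4f_0+f_+$ and $m=f_+-f_-$. For $U=(\rho,m)$ with $|m|<\rho$, the Maxwellian $M(U)$ is the unique positive vector with these moments and $Q(M(U))=0$.

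Letting $\e\to0$ formally, one is led to the Euler system of the model,
\begin{equation}\label{E}
\begin{cases}
\partial_t\rho+\partial_xm=0,\\[1mm]
\partial_tm+\frac13\partial_x\big(2\sqrt{\rho^2+3m^2}-\rho\big)=0.
\end{cases}
\end{equation}
This system is strictly hyperbolic and genuinely nonlinear. Data $U_0$ of small total variation therefore generate a global entropy solution $S_tU_0$, where $S$ is the $L^1$-Lipschitz semigroup of \cite{BC,Bre}, whose trajectories are the solutions of Glimm \cite{Gl}.

For smooth solutions of \eqref{E}, the limit was justified by Inoue and Nishida \cite{IN} and by Caflisch and Papanicolaou \cite{CP}; see \cite{BTV} for a relative entropy proof. Xin \cite{Xin} treated piecewise smooth solutions with weak, non-interacting shocks, and centered rarefaction waves were treated in \cite{WX}. Slemrod and Tzavaras \cite{ST} solved the Riemann problem through a self-similar modification of \eqref{B}. For related results on the Boltzmann equation we refer to \cite{HWWY,Yu}. In the works that allow shocks, the wave pattern is a prescribed finite one. General small BV solutions have been obtained as limits of artificial viscosity \cite{BB} and of the Jin--Xin relaxation \cite{Bi}, through uniform BV bounds. For \eqref{B} we know of no such bound, nor even of the uniform $L^\infty$ bound that compensated compactness would need. To our knowledge, the convergence of \eqref{B} through shock formation and general wave interactions has remained open.

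For the Navier--Stokes equations, Kang and Vasseur \cite{KV1,KV2} found a way around uniform bounds: a weighted relative entropy around a shifted viscous shock contracts under arbitrarily large perturbations. Huang, Wang, Wang and Wang \cite{HWWW} extended this to the composite of a shock and a rarefaction. They leave the rarefaction inviscid, absorb the resulting errors by a cut-off and by the expansion of the wave, and keep the waves apart by a one-sided bound on the shift. Contraction is lost, but the additive error disappears in the hyperbolic scaling. Chen, Kang and Vasseur \cite{CKaV} later reached small BV solutions of the barotropic Euler equations, building on the weighted front tracking of \cite{CKrV}.

The purpose of this paper is to carry the strategy of \cite{HWWW} over to the kinetic equation \eqref{B}. With $\nu_{\pm}=1$, $\nu_0=4$, the relative entropy is
\[
\eta(f|F)=\sum_j\eta_j(f|F),\qquad \eta_j(f|F)=\nu_j\Big(f_j\log\frac{f_j}{F_j}-f_j+F_j\Big).
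\]

\begin{theorem}\label{main}
Let $U_*=(\rho_*,m_*)$ with $|m_*|<\rho_*$. There are $\sigma_0,C>0$, depending only on $U_*$, with the following property. Assume
\begin{equation}\label{small}
\|U_0-U_*\|_{L^\infty}+\operatorname{TV}(U_0)\le\sigma_0 .
\end{equation}
Let $f^\e$ solve \eqref{B} with nonnegative data in $L^\infty(\R)$, not necessarily bounded uniformly in $\e$. Let $R_0,T>0$, and suppose that
\[
\cE_0:=\limsup_{\e\to0}\int_{|x|\le R_0+2T}\eta\big(f^\e(0,x)\,|\,M(U_0(x))\big)\,dx<\infty .
\]
Then
\begin{equation}\label{mainest}
\limsup_{\e\to0}\ \sup_{0\le t\le T}\int_{|x|\le R_0}\eta\big(f^\e(t)\,|\,M(S_tU_0)\big)\,dx\le C\big(\cE_0+\sqrt{T\cE_0}\,\big).
\end{equation}
\end{theorem}

No smallness of $\cE_0$ is required. If $\cE_0=0$, the whole family converges in $C([0,T];L^1_{\rm loc})$ on the stated interval. Initial layers are covered as well.

\begin{corollary}\label{cor}
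Let $f^{\rm in}\in L^\infty(\R)$ be nonnegative, with moments $U_0$ satisfying \eqref{small}. Then the solutions of \eqref{B} with data $f^{\rm in}$ converge to $M(S_tU_0)$ in $C([t_0,T];L^1_{\rm loc}(\R))$, for all $0<t_0<T$.
\end{corollary}

Two points in the proof deserve comment. First, the viscous theory controls the compressive term of a shock by a Poincar\'e inequality, and \eqref{B} has no diffusion. However, $\partial_tf_0=-Q/2$ after scaling, so near equilibrium the entropy production is a multiple of $|\partial_tf_0|^2$. We therefore write the shifted shock as $t=Y(x)$ and estimate on each line $x=\text{const}$.

Second, the entropy production does not prevent very large values of $f$ in the tails of the shock profile, and we do not prove a contraction around the profile. We use two functionals instead. A crude one, with a transition layer of unit width, tolerates arbitrary solutions but loses $O(\delta^2)$ per unit time for a shock of strength $\delta$ (Lemma \ref{crude}). A fine one, built on the exact profile, loses nothing as long as the solution is near the profile on average (Lemmas \ref{fine} and \ref{large}). A solution-dependent cut-off joins the two. Switching off the profile costs only $O(\delta^{1/2})$ times the entropy production that triggers the switch.

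Several devices come from earlier work. The weight proportional to the shock strength, and a shift that moves either at characteristic or at maximal speed, follow \cite{KV1,GKV}. The Glimm potential in the weight is from \cite{CKrV}. The passage from a bound on the shifts to a H\"older estimate is from \cite{CFK}. The bilinear bound \eqref{bil} is due to Tartar \cite{Ta2}.

Section 2 contains the elementary waves and the entropy identities. Section 3 gives local estimates for arbitrary solutions. The shift and the two functionals are studied in Section 4, and combined in Section 5 into a global estimate along one shock. Theorem \ref{main} and Corollary \ref{cor} are proved in Section 6.

\section{Reformulation and basic entropy identities}

Until Section 6 we use the variables $(t/\e,x/\e)$, still written $(t,x)$. Then \eqref{B} becomes
\begin{equation}\label{B1}
\partial_jf_j=\omega_jQ(f),\qquad \partial_j:=\partial_t+j\partial_x,\quad \omega_\pm=1,\quad\omega_0=-\tfrac12 .
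\end{equation}
A \emph{solution} means a positive $C^1$ solution of \eqref{B1} on $t\ge0$. Reference Maxwellians lie in a small compact neighbourhood of $M(U_*)$. Constants $c,C>0$ depend only on $U_*$, further dependence being shown by subscripts, and $|\cdot|$ is the maximum norm. By the symmetry $(x,j)\mapsto(-x,-j)$, it suffices to discuss 2-waves.

\subsection{Elementary waves and the shock profile}
For $\lambda>1$ set
\begin{equation}\label{evec}
e(\lambda)=\Big(-\frac2{\lambda+1},\,1,\,\frac2{\lambda-1}\Big),\qquad\text{so that}\quad(1-j\lambda)e_j=-2\omega_j .
\end{equation}
The vectors with zero moments are the multiples of $\omega$. Hence $1/\lambda$ is a characteristic speed at $M$ exactly when
\begin{equation}\label{char}
\tfrac12Q'(M)e(\lambda)=M_0-\frac{M_-}{\lambda-1}+\frac{M_+}{\lambda+1}=0 .
\end{equation}
This expression goes from $-\infty$ to $M_0$ on $(1,\infty)$ and has positive derivative at each zero. So there is one speed in $(0,1)$ and, by symmetry, one in $(-1,0)$. Since $Q(e)=1+4/(\lambda^2-1)>0$, differentiating \eqref{char} in the direction $e$ shows that $1/\lambda$ increases strictly in that direction. This is genuine nonlinearity.

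The upstream side of a 2-wave is its right side, and that of a 1-wave is its left side. The strength $\sigma$ of a wave is the downstream value of $M_0$ minus the upstream value. Shocks have $\sigma>0$ and rarefactions have $\sigma<0$.

Take a small 2-shock of strength $\delta$, with right state $M$ and speed $1/\lambda_0$. By the Rankine--Hugoniot conditions its left state is $M^l=M+\delta e$, where $e=e(\lambda_0)$. Put $k=Q(e)/2$ and
\begin{equation}\label{prof}
\theta(y)=\frac1{1+\exp(-k\delta y)},\qquad \tf(y)=M+\delta\theta(y)e .
\end{equation}
As $Q$ is quadratic and vanishes at $M$ and $M^l$,
\begin{equation}\label{prof2}
Q'(M)e=-2k\delta,\qquad\theta'=k\delta\theta(1-\theta),\qquad\tilde Q:=Q(\tf)=-2\delta\theta' .
\end{equation}
Thus $\tf(t-\lambda_0x)$ solves \eqref{B1}; it is Broadwell's profile \cite{Br}.

We record some algebra. Let
\[
\langle h,h'\rangle=\sum_j(1-j\lambda_0)\nu_j\frac{h_jh_j'}{M_j},\qquad e^\perp=\Big(1,0,-\frac{M_+}{M_-}\Big).
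\]
One has $Q'(M)h=-M_0^2\sum_j\nu_j\omega_jh_j/M_j=\frac12M_0^2\langle e,h\rangle$ and $Q'(M)e^\perp=0$. Together with $Q'(M)e=O(\delta)$, this gives
\begin{gather}
\langle e,e\rangle=O(\delta),\quad\langle e,e^\perp\rangle=0,\quad\langle e^\perp,e^\perp\rangle=\frac{(\lambda_0^2-1)M_0}{M_-^2}+O(\delta)\ge c,\label{alg1}\\
A:=\sum_jj\nu_j\frac{e_j^2}{M_j}\ge c,\qquad g:=\frac{4k}{M_0^2}=\sum_j\nu_j\omega_j\frac{e_j^2}{M_j^2}+O(\delta).\label{alg2}
\end{gather}

\subsection{Relative entropy}
Let $\phi(f)=\log\big(f_0^2/(f_+f_-)\big)$, and let $D=Q(f)\phi(f)$ be the entropy production. The inequality $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ yields
\begin{equation}\label{coll}
\big|f_0-\sqrt{f_+f_-}\big|\le\tfrac12\sqrt D,\qquad|Q|\le D+\sqrt D\,\min\big\{f_0,\sqrt{f_+f_-}\big\}.
\end{equation}
For every positive $C^1$ function $F(t,x)$,
\begin{equation}\label{ent}
\sum_j\partial_j\eta_j(f|F)=-D+Q(f)\phi(F)-\sum_j\nu_j(f_j-F_j)\,\partial_j\log F_j .
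\end{equation}
For $F,F'$ near $M(U_*)$ and $0\le u\le1$, convex duality gives
\begin{equation}\label{young}
u|f_j-F_j|\le\eta_j(f|F)+Cu^2,\qquad\eta_j(f|F')\le2\eta_j(f|F)+C|F-F'|^2 .
\end{equation}

As in \cite{HWWW}, a rarefaction needs no profile, because its expansion gives a term of good sign for all $f$.

\begin{lemma}\label{rare}
Let $M^l,M^r$ be joined by a small rarefaction of strength $\sigma$. There is a speed $v$ between the characteristic speeds of the two states such that, for all $f>0$,
\[
\sum_j(j-v)\big[\eta_j(f|M^r)-\eta_j(f|M^l)\big]\le D+C\sigma^2 .
\]
\end{lemma}

\begin{proof}
The logarithm of a Maxwellian is affine in $j$, so the rarefaction curve is a plane curve in logarithmic coordinates. By the mean value theorem it contains a state $M^*$, of characteristic speed $v$, such that $\log(M_j^r/M_j^l)=c_*e_j(1/v)/M_j^*$ with $0<c_*\le C|\sigma|$. By \eqref{evec}, the sum equals
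\[
-2vc_*\Big(\frac{f_+}{M_+^*}+\frac{f_-}{M_-^*}-\frac{2f_0}{M_0^*}\Big)+\sum_j\nu_j(j-v)(M^r_j-M^l_j).
\]
The bracket becomes a square when $f_0$ is replaced by $\sqrt{f_+f_-}$, and the last sum is $O(\sigma^2)$. By \eqref{coll}, the total is at most $C|\sigma|\sqrt D+C\sigma^2$.
\end{proof}

\section{A priori estimates on characteristic squares}

The $j$-characteristics are the level lines of $\xi_j=t-jx$ for $j=\pm1$, and the vertical lines for $j=0$. Integrals and lengths along them refer to $dt$. A \emph{rectangle} is a product of intervals in $(\xi_+,\xi_-)$, and $B_R(Z)=\{|\xi_\pm-\xi_\pm(Z)|\le R\}$. All such sets are assumed to lie in $t\ge0$.

For a rectangle $\Pi$ put $q=\iint_\Pi|Q|$. For $j=\pm1$ put $m_j=\int(\inf_\gamma f_j)\,d\xi_j$, where $\gamma$ runs over the $j$-characteristics of $\Pi$. Since $\sup_\gamma f_j\le\inf_\gamma f_j+\int_\gamma|Q|$,
\begin{equation}\label{bil}
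\iint_\Pi f_+f_-\le\tfrac12(m_++q)(m_-+q).
\end{equation}
Given a Maxwellian $M$, define
\[
\mu(Z,R)=\frac1{R^2}\iint_{B_{2R}(Z)}\big(|f_0-M_0|+|f_--M_-|\big)+\frac1R\iint_{B_{2R}(Z)}|Q| .
\]

\begin{lemma}\label{flat}
There are $\mu_0,A_0>0$ such that the following holds. Let $R\ge1$, $\mu=\mu(Z,R)\le\mu_0$ and $j=\pm1$. Let $\gamma$ be a $j$-characteristic of $B_R(Z)$, and $X_\gamma=\sup_\gamma|f_j-M_j|$.
\begin{enumerate}
\item $\sum_{i\ne j}\int_\gamma|f_i-M_i|\le C\mu R$ and $X_\gamma\le C\mu+C\int_\gamma|Q|$.
\item If $0<z<1$, $\mu\le c_z$ and $X_\gamma>z$, then
\[
X_\gamma\le C_z(1+\mu R)\int_\gamma D\,\one_{\{|f_j-M_j|>z/2\}} .
\]
\item If $R=1$, then at each point of $\gamma\cap B_{1/2}(Z)$ where $f_j\ge A_0$,
\[
\eta_j(f|M)\le C\int_\gamma D\,\one_{\{|f-M|>1\}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $i\in\{0,-1\}$. An $i$-characteristic that meets $B_R$ has length at least $R$ in $B_{2R}$. Along it, $\sup|f_i-M_i|\le R^{-1}\int|f_i-M_i|+\int|Q|$. Integrating over these characteristics gives the first bound for $j=1$. Hence $f_0$ and $f_-$ are within $C\mu$ of $M_0$ and $M_-$ on half of $\gamma$. There $|f_+-M_+|\le C(\mu+|Q|)$, and the second bound follows for $j=1$. Integrating it in $\xi_+$ gives the first bound for $j=-1$, and then the second in the same way.

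(2) Let $S=\gamma\cap\{|f_j-M_j|>z/2\}$ and $D_S=\int_SD$. Let $S'\subset\gamma$ be the set where one of the other two components deviates from $M$ by more than $cz$. By (1),
\[
\int_{S'}(1+f_{-j})\le C_z\mu R\le R/2 .
\]
For small $c$, on $S\setminus S'$ the ratio $f_0^2/f_{-j}$ is within $z/4$ of $M_j$, so $1+f_j\le C_zD$ there by \eqref{coll}. Since $f_j\le C_zX_\gamma$ on $\gamma$, we get $\int_Sf_+f_-\le C_z(D_S+X_\gamma\mu R)$. By \eqref{coll} again,
\[
\int_S|Q|\le C_z\big(D_S+\sqrt{D_SX_\gamma\mu R}\,\big).
\]
If $S\ne\gamma$, then $X_\gamma/2\le\int_S|Q|$. If $S=\gamma$, then $\inf_\gamma(1+f_j)\le C_zD_S$, so $X_\gamma\le C_zD_S+\int_S|Q|$. Young's inequality concludes in both cases.

(3) Let $F$ be the value of $f_j$ at the given point. The part of $\gamma$ in its future has length at least $1/4$. On it $f_j\ge cF$, because $\partial_jf_j\ge-f_{-j}f_j$ and $\int_\gamma f_{-j}\le C$. By (1), $f_0\le2M_0$ and $f_{-j}\ge M_{-j}/2$ on half of this part. If $A_0$ is large, there $|f-M|>1$ and $D\ge cF\log F$.
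\end{proof}

The next lemma assumes nothing about $f_+$. It excludes thin, massive beams that do not dissipate.

\begin{lemma}\label{prop}
Given $r_0\in(0,1)$ and $\mu_1>0$, there is $\kappa_1>0$ such that
\[
\iint_{B_{r_0}(Z)}\big(|f_0-M_0|+|f_--M_-|\big)+\iint_{B_4(Z)}D\le\kappa_1
\]
implies $\mu(Z,1)+\iint_{B_2(Z)}D\le\mu_1$.
\end{lemma}

\begin{proof}
Center the coordinates at $Z$, and take a sequence of pairs $(f,M)$ with $\iint_{B_4}D\to0$. We claim that if $f_0-M_0$ and $f_--M_-$ tend to zero in $L^1(B_r)$, $r\le2$, then $f-M$ and $Q$ tend to zero in $L^1(\Pi)$, where $\Pi=\{|\xi_+|\le5r/4,\ |\xi_-|\le r\}$. Constants may depend on $r$.

Choose a characteristic $\gamma_0=\{\xi_+=\xi^0\}$ of $\Pi$, with $|\xi^0|\le r/4$, on which the two differences tend to zero in $L^1$. Let $\Pi_s=\Pi\cap\{|\xi_+-\xi^0|\le s\}$ and $q(s)=\iint_{\Pi_s}|Q|$. Each $(+1)$-characteristic $\gamma$ of $\Pi_s$ has a portion of length at least $r/4$ lying vertically above or below $\gamma_0$. Transport from $\gamma_0$ bounds the $L^1$ norms of $f_0-M_0$ and $f_--M_-$ on that portion by $Cq(s)+o(1)$. As long as $q(s)$ is below a small constant, the argument of Lemma \ref{flat}(1) gives
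\begin{equation}\label{fplus}
\sup_\gamma|f_+-M_+|\le Cq(s)+o(1)+C\int_\gamma|Q| .
\end{equation}
Then $m_\pm\le C$ on $\Pi_s$, and \eqref{coll}, \eqref{bil} improve the bound to $q(s)=o(1)$. By continuity in $s$, $Q\to0$ in $L^1(\Pi)$. Now $f_--M_-\to0$ by transport, $f_+-M_+\to0$ by \eqref{fplus}, and $f_0-M_0\to0$ by \eqref{coll}. This proves the claim.

Repeating the argument with $+$ and $-$ exchanged, starting from $\Pi$, gives the same convergence on $B_{5r/4}$. Finitely many such steps lead from $B_{r_0}$ to $B_2$.
\end{proof}

\section{Estimates for the large and small perturbation parts}

Fix a 2-shock as in Section 2.1 and a solution $f$. We shall choose small constants $\beta,\mu_1$ and a large $C_0$, then $K$ large, then $z$, $\kappa$ and $\delta_0$ small, in this order. We always assume $\delta\le\delta_0$. Constants $C_z$ may also depend on $K$.

\subsection{The shift}
For a $C^1$ curve $t=Y(x)$ write $\lambda=Y'$ and $y=t-Y(x)$. Then $\partial_jy=1-j\lambda$ and $dt\,dx=dy\,dx$. Let
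\[
\cY=[-\tfrac12,\tfrac12],\qquad\Theta(y)=\int_{-\infty}^y\one_{\cY},\qquad a=1+K\delta(1-\Theta).
\]
The crude entropy densities and their production are
\begin{equation}\label{Ej}
E_j=(1+K\delta)(1-\Theta)\,\eta_j(f|M)+\Theta\,\eta_j(f|M^l),\qquad P=\sum_j\partial_jE_j .
\end{equation}
Put $\ell_j=\delta^{-1}\log(M_j^l/M_j)=e_j/M_j+O(\delta)$, which is affine in $j$. For $1\le\lambda\le2\lambda_0$, \eqref{ent} gives
\begin{gather}
P=-aD-\delta\Theta'\big(G(f,\lambda)+O(\delta)\big),\label{P}\\
G(f,\lambda):=\sum_j(1-j\lambda)\big[\nu_j\ell_j(f_j-M_j)+K\eta_j(f|M)\big],\notag
\end{gather}
where the $O(\delta)$ term does not depend on $f$. By \eqref{young},
\begin{equation}\label{Glow}
G(f,\lambda)\ge\tfrac K2(\eta_0+\eta_-)(f|M)-\tfrac CK-CK(\lambda-1)\,\eta_+(f|M).
\end{equation}
Note that $G(\cdot,1)$ is convex and does not involve $f_+$.

For $Z=(t,x)$ with $t\ge4$, set
\[
\bar f(Z)=\int_{\cY}f(t+y,x)\,dy,\qquad\mathfrak b(Z)=\mu(Z,1)+\iint_{B_2(Z)}D .
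\]
Choose a continuous function $\chi:\R^2\to[0,1]$ such that
\begin{align*}
\chi&=1\quad\text{if }t\ge5,\ \ \mathfrak b\le\mu_1\ \text{ and }\ G(\bar f,1)\le\beta/K,\\
\chi&=0\quad\text{if }t\le4,\ \text{ or }\ \mathfrak b\ge2\mu_1,\ \text{ or }\ G(\bar f,1)\ge2\beta/K .
\end{align*}
The shift is a solution of
\begin{equation}\label{shift}
Y'=\chi\lambda_c+(1-\chi),\qquad\lambda_c:=\lambda_0-\frac{2g}A\Big(\bar f_0-M_0-\frac\delta2\Big),
\end{equation}
the right side being evaluated at $(Y(x),x)$. Where $\chi>0$, \eqref{Glow} gives
\begin{equation}\label{wK}
|\bar f_0-M_0|\le C/K .
\end{equation}
Hence $1\le Y'\le2\lambda_0$. By Peano's theorem, a global solution passes through any given point. From now on $\chi,\bar f,\mathfrak b$ are evaluated on the curve. Where $\chi>0$, Lemma \ref{flat}(3) gives, for $j=\pm1$,
\begin{equation}\label{tail}
\int_{\cY}\eta_j(f|M)\,\one_{\{f_j\ge A_0\}}\,dy\le C\iint_{B_1(Y(x),x)}D\,\one_{\{|f-M|>1\}}\le C .
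\end{equation}

Let $h=f-\tf(y)$ and $\fq=Q(f)-\tilde Q$. Define the set of large perturbations and the relative entropy production by
\[
\Lambda=\{|f-M|>z\},\qquad\fd=\fq^2\one_{\Lambda^c}+D\,\one_{\{|f-M|>z^2\}} .
\]
Since $D$ and $Q^2$ are comparable on $\Lambda^c$,
\begin{equation}\label{dD}
D\le C(\fd+\delta^2\theta'^2),\qquad\fd\le C(D+\delta^2\theta'^2).
\end{equation}
Let $L_0\ge\delta^{-3/2}$ and $L=C_1L_0$, with $C_1$ a large constant. Fix a compact interval $J$ on which $Y\ge L$. For $x\in J$ put
\begin{gather*}
\cD(x)=\int_{|y|\le L}\fd\,dy,\qquad\Gamma(x)=\int_{\cY}(\eta_0+\eta_-)(f|\tf)\,dy,\\
\Gamma^\sharp=(\Gamma-C_0K^{-2})_+,\qquad\cN=\{x\in J:\mathfrak b>\mu_1\}.
\end{gather*}

\begin{lemma}\label{exc}
On $J$ we have $\one_{\{\chi<1\}}+|\lambda-\lambda_0|^2\le C\one_{\cN}+C_K\Gamma$. If $[x-4,x+4]\subset J$, then
\begin{equation}\label{N}
\one_{\cN}(x)\le C\int_{x-4}^{x+4}(\Gamma^\sharp+\cD)\,dx' .
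\end{equation}
\end{lemma}

\begin{proof}
If $\chi<1$ and $x\notin\cN$, then $G(\bar f,1)>\beta/K$. So $(\bar f_0,\bar f_-)$ is at distance at least $c/K$ from $(M_0,M_-)$, and $\Gamma\ge c_K$ by Jensen's inequality. If $\chi=1$, then $\lambda-\lambda_0=-\frac{2g}A\int_{\cY}h_0\,dy$ is bounded, and its square is at most $C\Gamma$.

The layer $\{y\in\cY\}$ contains a square $B_{r_0}(Y(x),x)$ with $r_0\ge c$. Let $x\in\cN$, and take $\kappa_1$ from Lemma \ref{prop}. If $\iint_{B_4}D\ge\kappa_1/2$, then \eqref{N} follows from \eqref{dD}. Otherwise, Lemma \ref{prop} and \eqref{young} give, for $0<u<1$,
\[
\frac{\kappa_1}2\le C\Big(\delta+u+\frac{C_0}{uK^2}+\frac1u\int_{x-1}^{x+1}\Gamma^\sharp dx'\Big).
\]
We fix $u$ small and then take $K$ large.
\end{proof}

\subsection{The crude estimate}
Let $D_*(x)=\min\{1,\ \iint_{B_2(Y(x),x)}D+\int_{\cY}D\,dy\}$.

\begin{lemma}\label{crude}
For $x\in J$,
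\[
\int_{\cY}G(f,\lambda)\,dy\ge c(\Gamma+K\Gamma^\sharp)-\frac CK\one_{\cN}-C_K\big(\delta+\sqrt{D_*}\big).
\]
\end{lemma}

\begin{proof}
Since $G$ is affine in $\lambda$, it suffices to treat $\lambda=1$ when $\chi<1$, and $\lambda=\lambda_c$ when $\chi>0$.

\emph{Step 1. The slope $1$.} By \eqref{Glow} and \eqref{young}, $\int_{\cY}G(f,1)\ge cK\Gamma-C/K$. This is enough on $\cN$. If $\chi<1$ and $x\notin\cN$, Jensen's inequality also gives $\int_{\cY}G(f,1)\ge\beta/K$. A convex combination of the two bounds yields $cK\Gamma$.

\emph{Step 2. Reduction to Maxwellians.} Let $\chi>0$. If $D_*=1$, the claim follows from \eqref{Glow} and \eqref{tail}, so assume $D_*<1$. By Lemma \ref{flat}(1), \eqref{bil} and \eqref{coll}, we have $\iint_{B_1}|Q|\le C\sqrt{D_*}$. Therefore
\begin{equation}\label{excess}
\int_{\cY}\big(|f_\pm-M_\pm|-C\mu_1\big)_+dy\le C\sqrt{D_*}.
\end{equation}
From $|\partial_yf_0|\le D+f_0\sqrt D$ and \eqref{wK}, $f_0$ is bounded on $\cY$, and
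\[
\sup_{\cY}|f_0-\bar f_0|+\int_{\cY}|Q|\,dy\le C\sqrt{D_*} .
\]
Let $\hat f_0=\bar f_0$, let $\hat f_-$ be the projection of $f_-$ onto $[M_--C\mu_1,M_-+C\mu_1]$, and let $\hat f_+=\hat f_0^2/\hat f_-$. The last two displays give $\int_{\cY}|f-\hat f|\le C\sqrt{D_*}$. With \eqref{tail}, we also get
\[
\int_{\cY}|\eta_j(f|M)-\eta_j(\hat f|M)|\,dy\le C\sqrt{D_*}\qquad\text{for all }j.
\]
So we may replace $f$ by the Maxwellian $\hat f$, which we write as
\[
\hat f_j=M_j\exp\big(\ell_j\alpha+jb(y)\big),\qquad|\alpha|\le C/K,\quad|b|\le C\mu_1 .
\]
Here $\alpha$ does not depend on $y$, and $\lambda_c-\lambda_0=-\frac{2g}A\alpha+O(\alpha^2+\delta)$.

\emph{Step 3. Expansion.} Write $G(\alpha,b,\lambda)$ for $G(\hat f,\lambda)$, and omit errors $O(K\delta)$. Taylor's formula, \eqref{evec} and \eqref{alg2} give
\begin{align*}
G(\alpha,0,\lambda)={}&-g\alpha^2-\tfrac23gK\alpha^3-(\lambda-\lambda_0)A\big(\alpha+\tfrac12K\alpha^2\big)\\
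&+O\big(|\alpha|^3+|\lambda-\lambda_0|\alpha^2\big).
\end{align*}
At $\lambda=\lambda_0$, by \eqref{alg1}, the part of $G$ without $K$ vanishes to second order in $(\alpha,b)$. The coefficient of $K$ is a positive multiple of $b^2$ plus terms of third order. For small $\mu_1$ and large $K$ this gives
\[
G(\alpha,b,\lambda_c)-G(\alpha,0,\lambda_c)\ge cKb^2-C|b|(|\alpha|+K\alpha^2).
\]
Consequently
\begin{equation}\label{cubic}
G(\alpha,b,\lambda_c)\ge g\alpha^2\Big(1+\frac{K\alpha}3-\frac CK\Big)+cKb^2 .
\end{equation}
If $K\alpha\ge-5/2$, the first term is at least $c\alpha^2$.

Suppose $K\alpha<-5/2$. Then $G(\alpha,0,1)\ge\frac{5}{8K}(\lambda_0-1)A-CK^{-2}\ge3\beta/K$, which fixes the choice of $\beta$. On the other hand $G(\bar f,1)<2\beta/K$. The function $G(\cdot,1)$ is convex, and its gradient at $(M_je^{\ell_j\alpha})_j$ is bounded by $C$. Hence either $\int_{\cY}|b|\ge c/K$, or $\delta+\sqrt{D_*}\ge c_K$. The first term of \eqref{cubic} is $O(K^{-2})$. In the first case it is absorbed by $cK\int_{\cY}b^2\ge c/K$, and in the second by the error term of the lemma. In all cases
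\[
\int_{\cY}G(f,\lambda_c)\,dy\ge c\alpha^2+cK\int_{\cY}b^2dy-C_K\big(\delta+\sqrt{D_*}\big).
\]
Finally, $\Gamma\le C(\alpha^2+\int_{\cY}b^2+\delta+\sqrt{D_*})$. For large $C_0$, the same bound holds for $\Gamma^\sharp$ without the term $\alpha^2$.
\end{proof}

\subsection{The cut-off and the fine estimate}
Let $\fe$ be the measure $(\cD+\delta\Gamma)\one_J\,dx$, plus a unit mass at each end point of $J$. Set
\[
r(y)=\max\{\delta^{-3/2},|y|\},\qquad\mathfrak m(x,y)=\int\Big(1+\frac{|x-x'|}{r(y)}\Big)^{-2}\fe(dx').
\]
Take a nonincreasing function $\chi_0$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $\sqrt{\chi_0}$ Lipschitz. For $x\in J$ define
\[
\zeta=\chi_0(\mathfrak m/\kappa)\,\chi_0(|y|/L_0),\qquad\cO=\{\mathfrak m>\kappa\}\cup\{|y|>L_0\}.
\]
The function $\zeta$ vanishes near the boundary of $J\times[-L,L]$ and is nonincreasing in $|y|$. It equals $\zeta_0(x):=\zeta(x,0)$ for $|y|\le\delta^{-3/2}$. Since $|\nabla\mathfrak m|\le C\mathfrak m/r$ and $\int\mathfrak m\,dx=2r\,\fe(\R)$,
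\begin{equation}\label{zeta}
1-\zeta\le\one_{\cO},\quad|\partial_j\zeta|\le C\delta^{3/2}\sqrt\zeta\,\one_{\cO},\quad|\{x:\mathfrak m(x,y)>\kappa\}|\le\frac{2r(y)}\kappa\fe(\R).
\end{equation}

Choose $\psi\in C^1(\R)$ with $\psi(u)=u^2/2$ for $|u|\le2z$, $0\le\psi\le\min\{u^2/2,Cz^2\}$ and $|\psi'|\le Cz$. Put $\Psi_j=\nu_j\psi(h_j)/M_j$, so that $\Psi_j\le\frac32\eta_j(f|\tf)$. The fine densities and their production are
\[
\tilde E_j=a\,\eta_j(f|\tf)+\tfrac12K\delta(\Theta-\theta)\Psi_j,\qquad\tilde P=\sum_j\partial_j\tilde E_j .
\]
The last term spreads half of the weight over the profile, but acts only on the truncated perturbation. The terms $f_j\log f_j$ cancel in $\tilde E_j-E_j$, and $\delta|\Theta-\theta|\le C\theta'$. Therefore
\begin{equation}\label{diff}
|\tilde E_j-E_j|\le C\theta'(\delta+|h|).
\end{equation}
The errors coming from $\Lambda$ are collected in
\[
\fl=\one_{\Lambda\cap\{\zeta>0\}}\Big[\delta\theta'(1+|f|)+\theta'|Q|+\delta\Theta'(\lambda-1)\big(1+\eta_+(f|M)\big)\Big].
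\]

\begin{lemma}\label{fine}
For $x\in J$,
\begin{align*}
\int\zeta\tilde P\,dy\le{}&-c\int\zeta\big(\fd+\delta\theta'|h|^2\one_{\Lambda^c}\big)dy-c\delta\zeta_0(\Gamma+K\Gamma^\sharp)\\
&+Cz\delta\one_{\cN}+C_K\int\fl\,dy .
\end{align*}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{Pt}
\begin{aligned}
\tilde P={}&aP_0-K\delta\Theta'\sum_j(1-j\lambda)\big(\eta_j(f|\tf)-\tfrac12\Psi_j\big)\\
&-\tfrac12K\delta\theta'\sum_j(1-j\lambda)\Psi_j+\tfrac12K\delta(\Theta-\theta)\sum_j\partial_j\Psi_j,
\end{aligned}
\end{equation}
where $P_0$ is the right side of \eqref{ent} with $F=\tf$. By \eqref{evec} and \eqref{prof2},
\begin{align}
\partial_jh_j={}&\omega_j\fq+j(\lambda-\lambda_0)\delta\theta'e_j,\label{dh}\\
P_0={}&-\fq\big(\phi(f)-\phi(\tf)\big)+2\delta\theta'\sum_j\nu_j\omega_j\Big(\frac{h_j}{\tf_j}-\log\frac{f_j}{\tf_j}\Big)\notag\\
&+(\lambda-\lambda_0)\delta\theta'\sum_jj\nu_j\frac{e_jh_j}{\tf_j}.\label{P0}
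\end{align}
Let $w$ be the projection of $h_0$ onto $[-2z,2z]$. Define $\bar w(x)$ and $\varrho(x)$ by
\[
\bar w=\int_{\cY}w\,dy,\qquad\lambda-\lambda_0=-\frac{2g}A\bar w+\varrho .
\]

\emph{Step 1. The set $\Lambda^c$.} Here $|h|\le2z$ and $w=h_0$. Put $p=h_--e_-w$. From $\fq=Q'(M)h+O(z|h|)$ we obtain
\[
h=we+pe^\perp+O(|\fq|+z|h|),\qquad|h|^2\le C(w^2+p^2+\fq^2).
\]
Then \eqref{alg1} and \eqref{alg2} yield
\begin{align*}
\langle h,h\rangle&\ge cp^2-Cz|h|^2-C\fq^2/z,\\
\textstyle\sum_j\nu_j\omega_jh_j^2/M_j^2&=gw^2+O\big(|h|(|p|+|\fq|+z|h|)\big),\\
\textstyle\sum_jj\nu_je_jh_j/\tf_j&=Aw+O(|p|+|\fq|+z|h|).
\end{align*}
Moreover,
\begin{gather*}
\phi(f)-\phi(\tf)=(1+O(z))\frac{\fq}{M_0^2}+O(\delta\theta'|h|),\\
\eta_j(f|\tf)-\tfrac12\Psi_j=(1+O(z))\frac{\nu_jh_j^2}{4M_j}.
\end{gather*}
By \eqref{dh}, the last term of \eqref{Pt} is at most
\[
CK\theta'\big(\fq^2+z|h||\fq|+\delta\theta'|\lambda-\lambda_0||h|\big).
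\]
Let $o$ stand for any quantity bounded by $C_K(z+\delta/z)$. Using $\theta'\le C\delta$, $Kz\le1$ and Young's inequality, we arrive at
\begin{equation}\label{smallpart}
\begin{aligned}
\tilde P\le{}&-(1-o)\frac{\fq^2}{M_0^2}+g\delta\theta'\big((w-\bar w)^2-\bar w^2\big)\\
&+\delta(\theta'+\Theta')\Big[-cKp^2+\Big(\frac CK+o\Big)(w^2+\bar w^2)+Cz|\varrho|\Big].
\end{aligned}
\end{equation}

\emph{Step 2. The set $\Lambda$.} Since $|\phi(\tf)|\le C\delta\theta'$, \eqref{ent} gives $P_0\le-D+C\delta\theta'(1+|f|+|Q|)$. As $\psi$ and $\psi'$ are bounded, on $\Lambda\cap\{\zeta>0\}$ we have
\begin{equation}\label{largepart}
\tilde P\le-D-cK\delta\Theta'(\eta_0+\eta_-)(f|\tf)+C_K\fl .
\end{equation}

\emph{Step 3. A Hardy inequality.} By \eqref{dh}, $|\partial_yw|\le|\fq|/2$. Since $|w-\bar w|\le1$,
\[
(w(y)-\bar w)^2\le\frac{1.1}4\,y\int_0^y\fq^2\one_{\Lambda^c}+C\int_{\cY}\fq^2\one_{\Lambda^c}+C\int_{|y'|\le\max\{|y|,1/2\}}|\fq|\one_\Lambda .
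\]
We use $\int_0^\infty y\theta'dy=\frac{\log2}{k\delta}$, $g=4k/M_0^2$ and $1.1\log2<0.77$. Because $\zeta$ is nonincreasing in $|y|$,
\begin{equation}\label{hardy}
g\delta\int\zeta(\theta'+\Theta')(w-\bar w)^2dy\le\frac{0.8}{M_0^2}\int\zeta\fq^2\one_{\Lambda^c}dy+C\int\fl\,dy .
\end{equation}

\emph{Step 4. Conclusion.} Multiply \eqref{smallpart} and \eqref{largepart} by $\zeta$ and integrate in $y$. Note that $\int\zeta\theta'\ge\zeta_0/2$, and that extending the term $-g\delta\theta'\bar w^2$ to $\Lambda$ costs at most $C\fl$. By \eqref{hardy},
\begin{align*}
\int\zeta\tilde P\le{}&-c\int_{\Lambda^c}\zeta\big(\fq^2+\delta(\theta'+\Theta')|h|^2\big)\\
&-\int_\Lambda\zeta\big(D+cK\delta\Theta'(\eta_0+\eta_-)(f|\tf)\big)+Cz\delta\zeta_0|\varrho|+C_K\int\fl .
\end{align*}
If $\chi=1$, then
\[
z|\varrho|\le Cz\int_{\cY}(|h_0|-2z)_+\le C\int_{\cY}\eta_0(f|\tf)\one_\Lambda,
\]
and this is absorbed for large $K$. If $\chi<1$, then $z|\varrho|\le Cz\one_{\cN}+C_Kz\Gamma$ by Lemma \ref{exc}, and the last term is absorbed for small $z$. To finish, observe that $\Gamma^\sharp\le\int_{\cY}(\eta_0+\eta_-)(f|\tf)\one_\Lambda$, and that on $\{z^2<|f-M|\le z\}$ one has $D\le C\fq^2+C_z\delta^2\theta'^2|h|^2$.
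\end{proof}

\begin{lemma}\label{large}
For each $u>0$, if $\kappa$ and $\delta_0$ are small enough, depending on $u,K,z$, then $\iint\fl\,dy\,dx\le u\int_J\cD\,dx$.
\end{lemma}

\begin{proof}
Let $r_n=2^n/\delta$ for $n\ge0$, $Z_0=\{|y|\le1/\delta\}$ and $Z_n=\{r_{n-1}<|y|\le r_n\}$. For each $n$, tile the $x$-axis by intervals $I$ of length $r_n$. Consider a cell $I\times Z_n$ that contains a point $(x_1,y_1)$ with $\zeta>0$. The cell lies in $B_R=B_R(Y(x_1),x_1)$, where $R=Cr_n$.

\emph{Step 1. Smallness on average.} Since $r_n\le2r(y_1)$ and $\mathfrak m(x_1,y_1)\le2\kappa$, for any fixed $C'$ we have
\begin{equation}\label{esmall}
\fe\big([x_1-C'r_n,x_1+C'r_n]\big)\le C\kappa .
\end{equation}
In particular this interval contains no end point of $J$, so it lies in $J$. On it $\int\Gamma\le C\kappa r_n$.

Let $I'=[x_1-C_2r_n,x_1+C_2r_n]$ with $R/r_n\ll C_2\ll C'$. By \eqref{young} and \eqref{tail}, there is $y_0\in\cY$ such that along the arc $\{y=y_0,\ x\in I'\}$,
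\begin{equation}\label{arc}
\int\big(|f_0-M_0|+|f_--M_-|\big)dx\le C(\delta+\sqrt\kappa)r_n,\qquad\int(\lambda-1)f_+dx\le Cr_n .
\end{equation}
Along the arc, $d\xi_\pm=(\lambda\mp1)dx$. By Lemma \ref{exc}, $\lambda=\lambda_c\ge1+c$ on $I'$ outside a set of measure $C_K\kappa r_n$. Hence the rectangle $\Pi$ whose opposite corners are the ends of the arc contains $B_{2R}$. It also lies in $\{|x-x_1|\le C'r_n,\ |y|\le L\}$, if $C_1$ is large.

On $\Pi$ we have $m_\pm\le Cr_n$ by \eqref{arc}, and $\iint_\Pi\fd\le C\kappa$ by \eqref{esmall}. Also
\[
|Q|\le|\tilde Q|+\sqrt\fd+\fd+\sqrt{\fd f_+f_-}.
\]
So \eqref{bil} gives $q\le C\delta r_n+C\sqrt\kappa\,(r_n+q)$, whence $q\le C(\delta+\sqrt\kappa)r_n$. Every vertical line and every $(-1)$-characteristic through $B_{2R}$ meets the arc inside $\Pi$. Transporting \eqref{arc}, we conclude that
\[
\mu:=\mu\big((Y(x_1),x_1),R\big)\le C(\delta+\sqrt\kappa).
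\]

\emph{Step 2. The terms with $\theta'$.} Take $z'=cz$ so small that $D\ge c_z$ on $\Lambda\cap\{|f_\pm-M_\pm|\le z'\}$. We may assume $z'/2\ge z^2$. By Lemma \ref{flat}(2),
\begin{equation}\label{badchar}
\sum_{j=\pm1}\int X_\gamma\one_{\{X_\gamma>z'\}}\,d\xi_j\le C_z(1+\mu R)\iint_{B_R}\fd .
\end{equation}
Since $\int_\gamma(1+f_{-j})\le CR$ on each $j$-characteristic, it follows that
\[
\iint_{B_R}(1+f_+)(1+f_-)\one_\Lambda\le C_zR(1+\mu R)\iint_{B_R}\fd .
\]
By \eqref{coll}, on $\Lambda$ and for small $\delta$,
\[
\delta\theta'(1+|f|)+\theta'|Q|\le\tfrac u2\fd+C_u\delta\theta'(1+f_+)(1+f_-).
\]
On $Z_n$ we have $\delta\theta'R(1+\mu R)\le C4^n\exp(-k2^{n-1})(\delta+\mu)$, which is summable in $n$. For fixed $n$ the squares $B_R$ have bounded overlap. So the first two terms of $\fl$ contribute at most $\big(\frac u2+C_{u,z}(\delta+\sqrt\kappa)\big)\int_J\cD$.

\emph{Step 3. The term with $\Theta'$.} Since $\lambda>1$ forces $\chi>0$, \eqref{tail} bounds the part where $f_+\ge A_0$ by $C\delta\int_J\cD$. The rest is at most $C\delta\iint\Theta'(\lambda-1)\one_{\Lambda\cap\{\zeta>0\}}$, and only cells with $n=0$ are involved. On each curve $y=\text{const}$, $(\lambda-1)dx\le d\xi_\pm$. By the choice of $z'$ and \eqref{badchar}, a cell therefore contributes at most
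\[
C_z\delta(1+\mu R)\iint_{B_R}\fd\le C_z(\delta+\sqrt\kappa)\iint_{B_R}\fd .
\]
Summing over the cells proves the lemma.
\end{proof}

\section{The global estimate along a shifted shock}

\begin{theorem}\label{global}
There are $K,\delta_0,c,C>0$, depending only on $U_*$, such that the following holds. For each 2-shock of strength $\delta\le\delta_0$ and each $\vartheta>0$, there is $L$ such that every solution $f$ and every curve $Y$ solving \eqref{shift} satisfy:
\begin{enumerate}
\item $1\le Y'\le2\lambda_0$, and $\int(P+aD)_+\one_{\{t\ge0\}}\,dy\le C$ for all $x$.
\item For each compact interval $J$ on which $Y\ge L$,
\begin{equation}\label{glob}
\int_J\int_{|y|\le L}P\,dy\,dx+c\delta\int_J|Y'-\lambda_0|^2dx\le\vartheta|J|+C .
\end{equation}
\end{enumerate}
The mirror statement holds for 1-shocks.
\end{theorem}

\begin{proof}
Part (1) follows from \eqref{P}, \eqref{Glow} and \eqref{tail}. For (2), integration by parts on $J\times[-L,L]$ gives
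\begin{equation}\label{split}
\iint P=\iint\zeta\tilde P+\iint(1-\zeta)P+\iint\sum_j(\tilde E_j-E_j)\,\partial_j\zeta .
\end{equation}
The first term is bounded by Lemma \ref{fine}.

For the second term we use \eqref{P}, \eqref{dD} and Lemma \ref{crude}. Let $u>0$ be a small constant. Then $C_K\delta\sqrt{D_*}\le uD_*+C_{K,u}\delta^2$, and
\[
D_*(x)\le C\Big(\cD(x)+\int_{x-2}^{x+2}\cD+\delta^4\Big)\qquad\text{if }[x-2,x+2]\subset J.
\]
If $\zeta_0(x)<1$, the whole vertical line lies in $\cO$, so $1-\zeta_0\le2\int\theta'\one_{\cO}dy$. Thus
\begin{align*}
\iint(1-\zeta)P\le{}&-c\iint(1-\zeta)\fd-c\delta\int_J(1-\zeta_0)(\Gamma+K\Gamma^\sharp)+\frac{C\delta}K|\cN|\\
&+Cu\int_J\cD+C_{K,u}\delta^2\iint\theta'\one_{\cO}+C .
\end{align*}
By \eqref{zeta} and \eqref{diff}, the last integrand in \eqref{split} is at most
\[
u\,\zeta\delta\theta'|h|^2\one_{\Lambda^c}+C_u\delta^2\theta'\one_{\cO}+C\fl .
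\]

We add the three bounds and apply Lemma \ref{large}. By \eqref{N}, $|\cN|\le C\int_J(\Gamma^\sharp+\cD)+8$, so the terms with $\cN$ are absorbed. We obtain
\[
\iint P\le-c\int_J(\cD+\delta\Gamma)\,dx+C_K\delta^2\iint\theta'\one_{\cO}+C .
\]
The cost of the cut-off is estimated by \eqref{zeta} and $\int\theta'r\,dy\le C\delta^{-3/2}$:
\[
\delta^2\iint\theta'\one_{\cO}\le\frac{C\delta^{1/2}}\kappa\Big(\int_J(\cD+\delta\Gamma)\,dx+2\Big)+2\exp(-k\delta L_0)\,|J| .
\]
The first term is absorbed when $\delta_0$ is small. The second contributes at most $\vartheta|J|$ when $L_0$ is large. Finally, Lemma \ref{exc} gives
\[
\delta\int_J|\lambda-\lambda_0|^2dx\le C_K\int_J(\cD+\delta\Gamma)\,dx+C,
\]
and \eqref{glob} follows.
\end{proof}

\section{Proof of the main theorem}

For fixed $\e$, we may approximate the data, boundedly and almost everywhere, by smooth functions with a positive lower bound. By the bound of \cite{Ta} and Gr\"onwall's inequality, the corresponding solutions converge boundedly in $C([0,T];L^1_{\rm loc})$. So we may assume that $f^\e$ is positive and $C^1$. Write $I_t=\{|x|\le R_0+2(T-t)\}$ in the original variables.

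\subsection{Facts from the hyperbolic theory}
We use two standard facts, valid for small total variation.

For an ordered list of waves let $V=\sum|\sigma_\alpha|$, and let $\cQ$ be the sum of $|\sigma_\alpha\sigma_{\alpha'}|$ over approaching pairs. These are the pairs with a 2-wave to the left of a 1-wave, and the pairs of the same family containing a shock. Replace two adjacent approaching waves $\sigma,\sigma'$ by the solution of the resulting Riemann problem. Then the outgoing strength of each family differs from the total incoming strength of that family by at most $C|\sigma\sigma'|$, and
\begin{equation}\label{glimm}
\Delta\cQ\le-\tfrac12|\sigma\sigma'|,\qquad\Delta(V+C\cQ)\le0 ;
\end{equation}
see \cite{Gl} and \cite[Chapter 7]{Bre}.

Next let $\bar U(t,x)$ be piecewise constant, with finitely many $C^1$ fronts $X_\alpha$, and modified at finitely many times $t_n$. Suppose each front is either a shock, with Rankine--Hugoniot speed $s_\alpha$, or a rarefaction jump moving between its two characteristic speeds. The error formula for Lipschitz semigroups, localized by finite propagation speed \cite[Theorem 2.9, Chapters 8--9]{Bre}, gives
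\begin{equation}\label{semi}
\begin{aligned}
\|\bar U(t)-S_tU_0\|_{L^1(I_t)}\le{}&C\|\bar U(0)-U_0\|_{L^1(I_0)}\\
&+C\sum_n\|\bar U(t_n+)-\bar U(t_n-)\|_{L^1(I_0)}\\
&+C\int_0^t\Big(\sum_{\rm shocks}\sigma_\alpha|\dot X_\alpha-s_\alpha|+\sum_{\rm raref.}\sigma_\alpha^2\Big)dt',
\end{aligned}
\end{equation}
where the last sums run over the fronts in $I_{t'}$.

\subsection{Front tracking with shifted shocks}
Fix $\sigma_1>0$. Choose a piecewise constant function with finitely many jumps, satisfying \eqref{small} and within $\sigma_1$ of $U_0$ in $L^1(I_0)$. Solve its Riemann problems and cut the rarefactions into jumps of size at most $\sigma_1$. Let $\sigma_2<\sigma_1/2$ be a positive number smaller than all the resulting sizes.

We work in the scaled variables, with distances $W_{n+1}=W_n/(16N)$, where $N$ and $W_0$ are specified below. Initially we displace the fronts by at most $2NW_0$, so that all gaps are at least $2W_0$. Rarefaction fronts move with the speed of Lemma \ref{rare}, and shocks move along the curves \eqref{shift}. The gap between adjacent non-approaching fronts cannot decrease: 1-fronts move left, 2-fronts move right, and the speeds of adjacent rarefaction fronts are ordered.

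Suppose $n$ steps have been made. When some gap first equals $W_n$, its two fronts are approaching, and we make the next step as follows.
\begin{enumerate}
\item[(a)] Replace one such pair by the outgoing waves, with the 1-wave at the left position and the 2-wave at the right position.
\item[(b)] Move all 1-fronts left, and all 2-fronts right, by $W_n/8$.
\item[(c)] Cut any outgoing rarefaction with $|\sigma|>2\sigma_1$ into $\lceil|\sigma|/\sigma_1\rceil$ equal jumps, spaced $W_n/(8N)$ apart.
\item[(d)] Delete any outgoing wave with $|\sigma|<\sigma_2$. Recompute the states from left to right, keeping the remaining strengths.
\end{enumerate}

The quantity $\sum_{\rm raref.}(|\sigma_\alpha|-\sigma_1)_+$ is initially zero. Since two rarefactions of one family never meet, it grows by at most $C|\sigma\sigma'|$ in (a). It drops by at least $\sigma_1/2$ for each front added in (c). By \eqref{glimm}, the number of initial and added fronts is thus at most a constant $N$ independent of $\sigma_2$, $\e$ and $f$. In particular there are at most $N$ deletions, and each changes the states by at most $C\sigma_2$.

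After a step all gaps are at least $2W_{n+1}$. Each step lowers $\cQ$ by at least $\sigma_2^2/2$, so the number of steps is bounded independently of $\e$ and $f$. Also $V\le C\sigma_0$ throughout. The list of states depends only on which pairs have interacted, so only finitely many shocks can ever occur. Given $\vartheta>0$, Theorem \ref{global} provides a length $L$ for each of them. We take $W_0$, independent of $\e$, so large that every $W_n$ in use exceeds $8L$ for all these lengths. Let $\bar U$ be the resulting piecewise constant function.

\subsection{The uniform entropy estimate}
To the constant state $U^i$ of $\bar U$ assign the weight
\[
a^i=\exp(C_3K\cQ)\prod(1+K\sigma_\alpha),
\]
where the product runs over the shocks that have $U^i$ on their upstream side. Here $C_3$ is a large constant, and $1\le a^i\le2$ for small $\sigma_0$. Define global densities $E_j$ to be $a^i\eta_j(f|M(U^i))$ away from the fronts. Across a shock, interpolate as in \eqref{Ej}. Across a rarefaction front, interpolate linearly over $|x-X_\alpha|\le1/2$. Then $\sum_jE_j$ is a weight $a(t,x)\in[1,2]$ times a convex combination of relative entropies. In the original variables put
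\[
\cE(t)=\int_{I_t}\sum_jE_j\,dx,\qquad\mathcal S(t)=\int_0^t\sum_{\text{shocks in }I_{t'}}\sigma_\alpha|\dot X_\alpha-s_\alpha|^2dt' .
\]

\emph{Between steps.} Integrate $\sum_j\partial_jE_j$, in the scaled variables, over the part of the cone $\{x\in I_t\}$ in a time slab without steps. The lateral flux has a good sign, since $E_j\ge0$ and $|j|\le1$. Away from the fronts the integrand is $-aD\le0$. By Lemma \ref{rare}, a rarefaction front contributes at most $C\sigma_\alpha^2$ per unit time.

The strips $|y|\le L$ around the shocks are disjoint from each other and from the other layers. For each shock we apply \eqref{glob} on the interval of those $x$ for which the whole segment $|y|\le L$ lies in the region of integration. The rest of its layer inside the region has $x$-length at most $CL$, because the boundary of the cone moves with speed $2$. There we use Theorem \ref{global}(1). Returning to the original variables,
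\begin{equation}\label{between}
\big[\cE+c\mathcal S\big]_{t'}^{t''}\le C(\sigma_1+N\vartheta)(t''-t')+CNW_0\,\e .
\end{equation}

\emph{At a step.} The weight $a(t,x)$ does not increase at any point. Indeed, by (a) and (b), the upstream side of each new shock, together with its layer, lies upstream of the layers of the shocks of its family from which it comes. Its strength exceeds the sum of theirs (possibly an empty sum) by at most $C|\sigma\sigma'|$. The function $\log(1+K\sigma)$ is subadditive and $K$-Lipschitz, so by \eqref{glimm} the factor $\exp(C_3K\cQ)$ compensates the excess.

The reference states change in two ways. On a set of measure at most $CNW_0\e$ they change by a bounded amount. There the relative entropy changes by at most $C(1+|f|)\le u\,\eta+C_u$, for any $u>0$. Elsewhere they change by at most $C\sigma_2d_n$, where $d_n$ is the number of deletions in the step. Thus
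\begin{equation}\label{jump}
\cE(t_n+)\le(1+u+C\sigma_2d_n)\,\cE(t_n-)+C\sigma_2d_n|I_0|+C_uNW_0\,\e .
\end{equation}

By \eqref{young}, $\limsup_{\e\to0}\cE(0)\le C(\cE_0+\sigma_1)$. We iterate \eqref{between} and \eqref{jump}, let $\e\to0$, and then let $u\to0$. Since $\sum_nd_n\le N$, and $N$ does not depend on $\sigma_2$ or $\vartheta$, we may choose $\sigma_2,\vartheta\le\sigma_1/N$. This gives
\begin{equation}\label{unif}
\limsup_{\e\to0}\ \sup_{t\le T}\big(\cE(t)+\mathcal S(t)\big)\le C\cE_0+C_{R_0,T}\,\sigma_1 .
\end{equation}

\subsection{Proof of \eqref{mainest}}
By \eqref{semi}, the Cauchy--Schwarz inequality and \eqref{unif},
\[
\limsup_{\e\to0}\ \sup_{t\le T}\|\bar U(t)-S_tU_0\|_{L^1(I_t)}\le C\sqrt{T\cE_0}+C_{R_0,T}\sqrt{\sigma_1}.
\]
The layers have total width at most $N\e$. So \eqref{young} gives
\[
\int_{I_t}\eta\big(f^\e|M(S_tU_0)\big)dx\le2\cE(t)+C\|\bar U(t)-S_tU_0\|_{L^1(I_t)}+CN\e .
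\]
Letting $\e\to0$ and then $\sigma_1\to0$ proves Theorem \ref{main}.\qed

\subsection{Proof of Corollary \ref{cor}}
Let $\Phi_s$ be the flow of $\dot f_j=\omega_jQ(f)$. It preserves the moments, and $\dot Q=-(f_-+f_0+f_+)Q$. Hence $\Phi_s(f^{\rm in})\to M(U_0)$ boundedly as $s\to\infty$.

For fixed $s$, $f^\e$ is bounded on $[0,\e s]\times\R$ uniformly in $\e$. Duhamel's formula, the continuity of translations in $L^1_{\rm loc}$ and Gr\"onwall's inequality give $f^\e(\e s)\to\Phi_s(f^{\rm in})$ in $L^1_{\rm loc}$. We apply Theorem \ref{main} to $f^\e(\cdot+\e s)$, with
\[
\cE_0=\int_{I_0}\eta\big(\Phi_s(f^{\rm in})\,|\,M(U_0)\big)\,dx .
\]
This tends to zero as $s\to\infty$. The conclusion follows from \eqref{young} and the $L^1$ continuity of $t\mapsto S_tU_0$.\qed

\end{document}
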